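\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\et}{\quad\mbox{and}\quad}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\hw}{\widehat{w}}
\newcommand{\hl}{\widehat{\lambda}}
\newcommand{\hth}{\widehat{\theta}}

\begin{document}

\baselineskip=17pt

\title{Approximation by algebraic integers of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\xi$ be a transcendental real number. In 1969, Davenport and Schmidt
proved that $\xi$ can be approximated by algebraic integers of degree at
most $N$ with an exponent close to $N/2$, whereas almost all real numbers
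admit the exponent $N$. Later improvements concern only terms of lower
order. We show that every interval $(d,2d]$ contains a degree $N$ for
which the exponent exceeds $N\log 2\cong 0.693N$. We also improve the
constant $1/2$ in all large degrees, unless $\xi$ is a $T$-number in
Mahler's classification. Similar results hold for the constant $2$ in
Gel'fond's criterion. Finally, we show that the uniform exponent of
approximation to $\xi$ by algebraic numbers of degree at most $n\ge3$ never
exceeds $17n/9-1$.
\end{abstract}

\maketitle

\section{Introduction}

The box principle produces integer points at which a given linear form is
small, but it says nothing about their position. When a constraint is
imposed on these points, part of the exponent may be lost, and the loss is
governed by a problem of uniform approximation. For example, W.~M.~Schmidt
showed in \cite{Sc76} that, for the form $x_0+x_1\alpha+x_2\beta$ under the
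constraint $x_1,x_2>0$, the golden ratio can be used in place of
Dirichlet's exponent $2$, and D.~Roy proved in \cite{R14} that this is
optimal. Here we consider an older problem of the same kind, where the
linear form is the value of a polynomial at a real number, and the
polynomial is required to be monic.

Throughout the paper, we fix a transcendental real number $\xi$. We write
$H(P)$ for the largest absolute value of the coefficients of a polynomial
$P$, and $H(\alpha)$ for that of the irreducible polynomial over $\bZ$ of an
algebraic number $\alpha$. Let $\tau_N$ be the supremum of all $\tau$ for
which infinitely many algebraic integers $\alpha$ of degree at most $N$
satisfy
\[
 |\xi-\alpha|\le H(\alpha)^{-\tau}.
\]
Let $\hl_n$ be the supremum of all $\lambda$ for which the system
\[
 |y_0|\le X,\quad \max_{1\le i\le n}|y_0\xi^i-y_i|\le X^{-\lambda}
\]
has a non-zero solution in $\bZ^{n+1}$ for each large $X$. Let $\hw_n$
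(resp.\ $w_n$) be the supremum of all $w$ for which the system
\[
 \deg P\le n,\quad H(P)\le X,\quad |P(\xi)|\le X^{-w}
\]
has a non-zero solution $P\in\bZ[T]$ for each large $X$ (resp.\ for
arbitrarily large $X$). For almost all $\xi$, we have $\tau_N=N$,
$\hl_n=1/n$ and $\hw_n=w_n=n$. For an arbitrary $\xi$, the basic result
comes from \cite{DS}.

\begin{theoremA}[Davenport and Schmidt]
For each $n\ge1$, we have $\tau_{n+1}\ge 1+1/\hl_n$. Moreover
$1/\hl_n\ge\lfloor n/2\rfloor$ and $\hw_n\le 2n-1$.
\end{theoremA}

The last inequality is a version of Gel'fond's transcendence criterion.
Davenport and Schmidt also gave a sharper bound for $\tau_3$, which Roy
showed to be optimal \cite{R03}. In large degree, the gap of a factor $2$
between Theorem A and the generic values has remained. M.~Laurent \cite{La}
replaced $\lfloor n/2\rfloor$ by $\lceil n/2\rceil$, and A.~Po\"els and Roy
\cite{PR} obtained $1/\hl_n\ge n/2+a\sqrt{n}$ with an explicit $a>0$. After
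work of Y.~Bugeaud and J.~Schleischitz \cite{BuS}, Po\"els \cite{Po24} proved
that $\hw_n\le 2n-n^{1/3}/3$ for large $n$. As far as we know, it was still
conceivable that some $\xi$ has $\tau_N\sim N/2$ or $\hw_n\sim 2n$.

In Wirsing's problem \cite{Wi}, where all algebraic numbers of degree at
most $n$ are allowed, the corresponding constant $1/2$ was raised to
$1/\sqrt3$ by D.~Badziahin and Schleischitz \cite{BaS}, and then to
$1/(2-\log2)$ by Po\"els \cite{Po25}. The authors of \cite{BaS} also obtained
the constant $0.6408$ along a subsequence of degrees. They pointed out that
their method does not apply to algebraic integers, and conjectured that their
bounds remain true for these. In this paper, we improve the leading constants
of Theorem A. In particular, we prove the subsequence part of that
conjecture, with the larger constant $\log 2$.

\section{Main results and notation}

It is convenient to put
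\[
 \theta_n=w_n+1,\quad \hth_n=\hw_n+1 \et \omega_n=1+1/\hl_n,
\]
so that $\omega_n\le n+1\le\hth_n\le\theta_n$ by the box principle. Our first
result ties together the degrees of a dyadic interval.

\begin{theoremB}
For each integer $d\ge1$, we have
\[
 \frac{1}{\omega_{2d-1}}+\sum_{n=d}^{2d-1}\frac{1}{\omega_n}
 \le 1\le
 \frac{d}{\hth_d}+\sum_{n=d}^{2d-1}\frac{1}{\hth_n}\,.
\]
\end{theoremB}

\begin{corollary}
\label{cor1}
For each $d\ge1$, there is an integer $N$ with $d<N\le 2d$ such that
infinitely many algebraic integers $\alpha$ of degree at most $N$ satisfy
\[
 |\xi-\alpha|\le H(\alpha)^{-N\log 2}.
\]
There is also an integer $n$ with $d\le n<2d$ such that
$\hw_n+1<(1+\log2)(n+1)$.
\end{corollary}

Indeed, if we had $\omega_n\le(n+1)\log2$ for $d\le n<2d$, then the left
member in Theorem B would be at least
$(\log2)^{-1}\sum_{j=d}^{2d-1}1/j>1$. So $\tau_{n+1}\ge\omega_n>(n+1)\log2$
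for one such $n$, by Theorem A. The second assertion follows similarly from
$d/(d+1)+\sum_{j=d+1}^{2d}1/j<1+\log 2$.

Our second result concerns a single degree.

\begin{theoremC}
Suppose that $w_n$ is finite.
\begin{itemize}
\item[(i)] If $n\ge3$, then
 $\displaystyle \hw_n\le 2n-1-\min\Big\{\frac n9,\,\frac{n^2}{4(w_n+1)}\Big\}$.
\item[(ii)] If $n\ge 6$, then
 $\displaystyle \tau_{n+1}\ge 1+\frac{1}{\hl_n}
   \ge \frac n2+1+\frac{n^2}{50(w_n+1)}$.
\end{itemize}
\end{theoremC}

Recall that $\xi$ is an $S$-number if $w_n=O(n)$, a $U$-number if some $w_n$
is infinite, and a $T$-number otherwise. Following Bugeaud and Laurent
\cite{BL}, let $\hw_n^*$ be the supremum of all $w$ such that, for each large
$X$, some algebraic number $\alpha$ of degree at most $n$ has
$H(\alpha)\le X$ and $|\xi-\alpha|\le H(\alpha)^{-1}X^{-w}$. We have
$\hw_n^*\le\hw_n$, and the upper bounds for $\hw_n^*$ that we know of are of
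the form $2n-o(n)$.

\begin{corollary}
\label{cor2}
\textup{(i)} If $\xi$ is not a $T$-number, then
\[
 \liminf_{N\to\infty}\frac{\tau_N}{N}>\frac12
 \et
 \limsup_{n\to\infty}\frac{\hw_n}{n}<2.
\]
\textup{(ii)} For every $\xi$ and every $n\ge3$, we have $\hw_n^*\le 17n/9-1$.
\end{corollary}

We do not obtain an improvement of the constants of Theorem A that holds for
all $\xi$ in every degree: for a $T$-number, there could still be
exceptional degrees. However, they are rare. If $n\ge6$ and
$\tau_{n+1}\le(1/2+\epsilon)n$, then Theorem C and Lemma \ref{known} below
give $\tau_{m+1}\ge m+2-n$ whenever $n\le m\le n/(50\epsilon)$.

The bound $\hw_n\le 2n-1$ comes from the resultant of two coprime
polynomials that are small at $\xi$. In \cite{Po24,Po25}, Po\"els replaces it
by determinants built on many polynomials. To prove Theorem B, we take
polynomials as in \cite{Po25}, realizing the successive minima of one convex
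body, and we test each minimum against a different degree. To prove Theorem
C, we observe that, if a bound of Theorem A is almost attained, then
approximations of comparable size satisfy a relation whose coefficients are
polynomials of small degree. The main point is that these coefficients also
have small height. One of them is then so small at $\xi$ that it contradicts
Gel'fond's criterion in low degree. The exponent $w_n$ is only used to
place the construction at a scale where that criterion applies.

We now fix the notation. Constants implied by $O$, $\ll$ and $\asymp$ depend
only on $\xi$, on the degrees, and on the auxiliary exponents that have been
fixed. For a ring $A$, the symbols $A[T]_{\le n}$ and $A[T]_{<n}$ have their
obvious meaning. We denote by $\|P\|$ the Euclidean norm of the coefficient
vector of $P$, so that $\|PQ\|\asymp\|P\|\,\|Q\|$. For non-zero $P\in\bZ[T]$,
we denote by $h(P)\ge0$ the logarithm of its Mahler measure, and we put
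\[
 v(P)=h(P)-\log|P(\xi)|.
\]
Both $h$ and $v$ are additive on products, and
$h(P)\le\log\|P\|\le h(P)+O(1)$. By \emph{irreducible}, we mean
non-constant and irreducible in $\bZ[T]$. If $Q$ is irreducible and
$h(P)<h(Q)$, then $P$ and $Q$ are coprime, by which we mean coprime in $\bQ[T]$.

The definitions of the exponents translate as follows. If $\Theta>\theta_n$,
then
\begin{equation}
\label{F1}
 v(P)\le\Theta h(P)+O(1)\quad\text{for each non-zero } P\in\bZ[T]_{\le n}.
\end{equation}
By additivity, $\theta_n$ is the upper limit of $v(Q)/h(Q)$ over irreducible
$Q$ of degree at most $n$, as $h(Q)\to\infty$. If $1<W<\hth_n$, then, for
each large $t$, there is a non-zero $P\in\bZ[T]_{\le n}$ with
\begin{equation}
\label{F2}
 h(P)<t \et |P(\xi)|\le e^{-(W-1)t}.
\end{equation}
If $\Omega>\omega_n$, then, for each large $t$, there is a linear form $y$ on
$\bR[T]_{\le n}$, which is \emph{integral} in the sense that it maps
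$\bZ[T]_{\le n}$ into $\bZ$, such that
\begin{equation}
\label{F3}
 1\le|y(1)|\le e^{(\Omega-1)t}
 \et
 |y(P)-y(1)P(\xi)|\le e^{-t}\|P\| \quad\text{for all } P.
\end{equation}

As is usual in parametric geometry of numbers, we introduce for each $q\ge0$
the Euclidean norm
\[
 \|P\|_q=\big(\|P\|^2+e^{2q}P(\xi)^2\big)^{1/2}.
\]
It satisfies $\|TP\|_q\ll\|P\|_q$. For this norm, the lattice
$\bZ[T]_{\le n}$ has covolume $\asymp e^q$. Thus, by Minkowski's theorem, the
logarithms $L_1\le\dots\le L_{n+1}$ of its successive minima satisfy
\begin{equation}
\label{mink}
 L_1+\dots+L_{n+1}=q+O(1).
\end{equation}
Hadamard's inequality, applied to the Sylvester matrix, also gives the classical
estimate
\begin{equation}
\label{res}
 \min\{v(P),v(Q)\}\le n\,h(P)+m\,h(Q)+O(1)
\end{equation}
for non-zero coprime $P\in\bZ[T]_{\le m}$ and $Q\in\bZ[T]_{\le n}$. We
conclude this section with two elementary facts.

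\begin{lemma}
\label{dual}
Let $\Omega>\omega_n$. If $\bR[T]_{\le n}$ is spanned by integer polynomials
$P$ with $\log\|P\|_q\le s$, then $q\le\Omega s+O(1)$.
\end{lemma}

\begin{proof}
Choose $y$ as in \eqref{F3} with $t=s+c$, where $c$ is a large constant. One
of the given polynomials has $y(P)\neq0$, and so
$1\le e^{(\Omega-1)(s+c)+s-q}+e^{-c}$.
\end{proof}

\begin{lemma}
\label{growth}
Let $V$ be a subspace of $\bQ[T]$ of finite dimension $r\ge1$. If
$\dim(V+TV)\le r+1$, then $V=P\,\bQ[T]_{<r}$ for some $P$.
\end{lemma}

\begin{proof}
Let $V_i$ consist of all $P$ with $P,TP,\dots,T^iP\in V$. As
$TV_1=V\cap TV$, the space $V_1$ has codimension at most $1$ in $V$. So
$V_{i+1}=\{P\in V_i\,;\,T^iP\in V_1\}$ has codimension at most $1$ in $V_i$.
Hence $V_{r-1}$ contains a non-zero polynomial $P$, and it has the required
property.
\end{proof}

\section{Proof of Theorem B}

The first lemma is due to Po\"els \cite[\S5]{Po25}.

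\begin{lemma}
\label{span}
Let $R_1,\dots,R_j\in\bZ[T]_{\le d}$ be linearly independent, with $j\ge2$
and $R_1,R_2$ coprime. Put $n=2d+1-j$. Then the products $T^iR_l$ of degree
at most $n$ span $\bQ[T]_{\le n}$.
\end{lemma}

\begin{proof}
Let $V$ be the span of the $R_l$ and let $m\le d$ be their largest degree. The
space $V^{(i)}=V+TV+\dots+T^iV$ contains two coprime polynomials, and one
polynomial of degree $m+i$. So it can have the form described in Lemma
\ref{growth} only if it is equal to $\bQ[T]_{\le m+i}$. Thus its codimension
in $\bQ[T]_{\le m+i}$ decreases strictly with $i$ until it vanishes, and then
remains $0$. It starts at $m+1-j\le n-m$.
\end{proof}

The next lemma is a variant of the construction of \cite[\S4]{Po25}, which
goes back in part to \cite{Wi}. We allow $w_d$ to be infinite.

\begin{lemma}
\label{bottom}
Let $d\ge1$ and $0<\epsilon<1/2$. For some arbitrarily large values of $t$,
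there exist $q\ge t$ and linearly independent coprime polynomials
$P,Q\in\bZ[T]_{\le d}$ such that $\|P\|_q\ll e^t$ and $\|Q\|_q\ll e^t$, while
$\|R\|_q\gg e^{(1-\epsilon)t}$ for each non-zero $R\in\bZ[T]_{\le d}$.
\end{lemma}

\begin{proof}
We first find an irreducible $Q\in\bZ[T]_{\le d}$ with $t=h(Q)$ arbitrarily
large, and a number $\Theta\ge2$, such that
\[
 v(Q)\ge(1-\epsilon)\Theta t
 \et
 v(R)\le\Theta h(R)+O(1)
\]
for each non-zero $R\in\bZ[T]_{\le d}$ with $h(R)<t$. If $\theta_d$ is finite,
any fixed $\Theta$ with $\theta_d<\Theta<\theta_d/(1-\epsilon)$ will do.
Otherwise, we let $Q$ maximize $v(Q)/h(Q)$ among the irreducible polynomials of
degree at most $d$ with $1\le h(Q)\le t_0$, for a large $t_0$, and we let
$\Theta$ be this maximum. The second inequality then follows by factoring $R$,
with an error term that is independent of $\Theta$.

Let $P$ minimize $|P(\xi)|$ among the non-zero elements of $\bZ[T]_{\le d}$
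with $h(P)<t$. It is prime to $Q$. Put
\[
 q=t-\log\max\{|P(\xi)|,|Q(\xi)|\}.
\]
Then $q\ge t$, and both $\|P\|_q$ and $\|Q\|_q$ are $\ll e^t$. Now let
$R\in\bZ[T]_{\le d}$ be non-zero and put $s=\log\|R\|_q$. If $h(R)\ge t$,
then $s\ge t$. Suppose that $h(R)<t$. If $|P(\xi)|\ge|Q(\xi)|$, we have
$s\ge q+\log|P(\xi)|=t$. Otherwise $q=v(Q)$ and
\[
 q-s\le v(R)-h(R)\le(\Theta-1)s+O(1),
\]
so that $s\ge q/\Theta-O(1)\ge(1-\epsilon)t-O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $t,q,P,Q$ be as in Lemma \ref{bottom}, and let $L_1,\dots,L_{d+1}$ be the
logarithms of the minima of $\bZ[T]_{\le d}$ for $\|\cdot\|_q$. We have
$t\le L_1+\epsilon q+O(1)$. Extend $R_1=P$, $R_2=Q$ to a linearly
independent sequence $R_1,\dots,R_{d+1}$ in $\bZ[T]_{\le d}$ with
$\log\|R_j\|_q\le L_j$ for $j\ge3$. Lemmas \ref{span} and \ref{dual},
applied to $R_1,\dots,R_j$, give
\[
 L_j\ge\frac{q}{\omega_{2d+1-j}+\epsilon}-\epsilon q-O(1)
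 \qquad(2\le j\le d+1),
\]
and the estimate for $j=2$ also holds with $L_1$ in place of $L_2$. We add
these $d+1$ inequalities, use \eqref{mink}, and divide by $q$. Letting first
$q\to\infty$ and then $\epsilon\to0$, we obtain the first inequality of the
theorem.

For the second one, let $L'_1,\dots,L'_{2d}$ be the logarithms of the minima of
$\bZ[T]_{\le 2d-1}$ for the same $q$. For $d\le n<2d$, put
$W_n=\hth_n-\epsilon$. Applying \eqref{F2} with the parameter $q/W_n$, we find
a non-zero $P_n\in\bZ[T]_{\le n}$ with $\log\|P_n\|_q\le q/W_n+O(1)$. Its
multiples by $1,T,\dots,T^{2d-1-n}$ show that
\[
 L'_{2d-n}\le q/W_n+O(1)\qquad(d\le n<2d).
\]
By Lemma \ref{span} with $j=2$, each of the $d$ remaining numbers $L'_j$ is at
most $t+O(1)$. Moreover $(1-\epsilon)t\le q/W_d+O(1)$, by Lemma
\ref{bottom} applied to $R=P_d$. We conclude with \eqref{mink} as before.
\end{proof}

\section{Relations of small degree}

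The following lemma shows that a relation of large height forces a small
covolume. We will use it to bound the heights of relations. For the
recurrence relation of a single point, this idea appears in \cite{DS} and
\cite{La}.

\begin{lemma}
\label{covol}
Let $\varphi$ be a homomorphism from
$M=\bZ[T]_{<\ell_1}\times\dots\times\bZ[T]_{<\ell_s}$ into a lattice of a
Euclidean space, which maps the monomials of the $i$-th factor to vectors of
norm $\ll e^{t_i}$. Suppose that, for some integer $r\ge0$ and some non-zero
$(B_1,\dots,B_s)\in\bZ[T]^s$, its kernel is
\[
 \{(UB_1,\dots,UB_s)\,;\,U\in\bZ[T]_{<r}\}.
\]
Let $\sigma$ be the largest of the numbers $h(B_i)+t_i$ with $B_i\neq0$. Then
the logarithm of the covolume of $\varphi(M)$ is at most
$\ell_1t_1+\dots+\ell_st_s-r\sigma+O(1)$.
\end{lemma}

\begin{proof}
Endow $M\otimes\bR$ with the norm $(\sum_i e^{2t_i}\|U_i\|^2)^{1/2}$. Then $M$
has covolume $\exp(\sum_i\ell_it_i)$. For each $U\in\bR[T]_{<r}$, the point
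$(UB_1,\dots,UB_s)$ has norm $\asymp e^\sigma\|U\|$, and so the kernel has
covolume $\asymp e^{r\sigma}$. The ratio of these two covolumes is the
covolume of $M/\ker\varphi$ for the quotient norm. The conclusion follows
because $\varphi$ induces a linear map of norm $O(1)$ which sends this lattice
isomorphically onto $\varphi(M)$.
\end{proof}

We need Gel'fond's criterion in a form that takes the degree into account.

\begin{lemma}
\label{gelfond}
Let $k\ge1$. There are arbitrarily large numbers $X$ such that any non-zero
$B\in\bZ[T]$ with $\deg B\le\mu\le k$ and $h(B)\le b<X$ satisfies
\[
 b-\log|B(\xi)|\le\mu X+kb+O(1).
\]
\end{lemma}

\begin{proof}
The function $v$ is unbounded on the irreducible polynomials of degree at
most $k$. So we can choose one of them, $Q$, with $X=h(Q)$ arbitrarily large,
such that $v(C)\le v(Q)$ for all those $C$ with $h(C)<X$. For such $C$, the
inequality \eqref{res} gives $v(C)\le X\deg C+k\,h(C)+O(1)$. Summing over the
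factors of $B$, we get $v(B)\le\mu X+k\,h(B)+O(1)$. It remains to add
$b-h(B)\le k(b-h(B))$.
\end{proof}

The two statements of the next lemma are due respectively to Schleischitz
\cite{Sch} and to Bugeaud and Schleischitz \cite{BuS}. We include the short
proofs.

\begin{lemma}
\label{known}
Let $1\le k\le n$.
\begin{itemize}
\item[(i)] We have $\omega_n\ge\min\{\theta_k,\,n+2-k\}$.
\item[(ii)] If $\hth_n>n+k$, then $v(R)\le(n+k)h(R)+O(1)$ for each non-zero
 $R\in\bZ[T]_{\le k}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $1<W<\min\{\theta_k,n+2-k\}$. Choose an irreducible $Q$ of degree at
most $k$ with $t=h(Q)$ large and $v(Q)\ge Wt$, and then
$P\in\bZ[T]_{\le n+1-k}$ as in \eqref{F2}. These polynomials are coprime and
the sum of their degrees is at most $n+1$. So their multiples by powers of $T$
span $\bR[T]_{\le n}$. Lemma \ref{dual} with $q=Wt$ gives $W\le\omega_n$.

(ii) We may assume that $R$ is irreducible and that $t=h(R)$ is large. Let
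$n+k<W<\hth_n$ and let $P\in\bZ[T]_{\le n}$ satisfy \eqref{F2}. Then
$v(P)$ exceeds $k\,h(P)+nt$ by at least $(W-n-k)t$. So \eqref{res} gives
$v(R)\le k\,h(P)+nt+O(1)$.
\end{proof}

We end with two lemmas on linear forms. For a form $y$ on $\bR[T]_{\le n}$
and for $U\in\bR[T]_{\le j}$, we denote by $Uy$ the form $P\mapsto y(UP)$ on
$\bR[T]_{\le n-j}$. When $y$ satisfies \eqref{F3}, we put
$q(y)=t+\log|y(1)|$, so that $t\le q(y)\le\Omega t$. For $q\ge q(y)$, the
forms $T^iy$ then have norm $\ll e^{-t}$ for the norm dual to $\|\cdot\|_q$.
Moreover, for non-zero $P\in\bZ[T]_{\le n}$,
\begin{equation}
\label{kill}
 y(P)=0\quad\Longrightarrow\quad v(P)\ge q(y)-O(1).
\end{equation}

\begin{lemma}
\label{dualcovol}
Let $\Lambda$ be a group of integral forms on $\bR[T]_{\le m}$ whose common
kernel is $P\,\bR[T]_{<r}$, where $r\ge0$ and $P\in\bZ[T]$ is primitive. Then,
for the norm dual to $\|\cdot\|_q$, its covolume is $\gg e^{r h(P)-q}$.
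\end{lemma}

\begin{proof}
The group $\Lambda$ has finite index in the dual of the lattice
$\bZ[T]_{\le m}/P\,\bZ[T]_{<r}$. The covolume of this dual is that of
$P\,\bZ[T]_{<r}$, which is $\gg\|P\|^r$, divided by that of $\bZ[T]_{\le m}$.
\end{proof}

The last lemma is essentially \cite[Lemma 3.1]{BaS}, itself adapted from
\cite{La}.

\begin{lemma}
\label{nondeg}
Let $\Omega>\omega_n$ with $\Omega\ge(n+2)/2$, and let $y$ satisfy \eqref{F3}
with $t$ large enough. If $j\le n$ and if $Py$ vanishes on $\bR[T]_{\le n-j}$
for some non-zero $P\in\bZ[T]_{\le j}$, then $j\ge n+2-\Omega$.
\end{lemma}

\begin{proof}
Take $j$ minimal and $P$ primitive. Then $j\ge1$. Suppose that $j<n+2-\Omega$,
so that $r=n+2-2j$ is positive. By minimality of $j$, the forms
$y,Ty,\dots,T^{j-1}y$ are linearly independent on $\bR[T]_{\le n+1-j}$. They
vanish on $P\,\bR[T]_{<r}$, which has codimension $j$. With $q=q(y)$, Lemma
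\ref{dualcovol} thus gives $q\ge r\,h(P)+jt-O(1)$. By Lemma \ref{known} (i), we
have $\theta_j\le\omega_n<\Omega$, and so $h(P)\ge q/\Omega-O(1)$ by
\eqref{kill} and \eqref{F1}. Since $t\ge q/\Omega$, we get
$q\ge(n+2-j)q/\Omega-O(1)$. This is impossible for large $t$.
\end{proof}

\section{Proof of Theorem C}

\subsection*{Proof of (i)}
Put
\[
 c=\min\Big\{\frac19,\frac{n}{4\theta_n}\Big\},\quad
 \delta=\frac{3c}{2} \et k=\Big\lfloor\frac n3\Big\rfloor .
\]
Suppose, contrary to the claim, that there exists $W$ with
$(2-c)n<W<\hth_n$. Let $X$ be a large number provided by Lemma \ref{gelfond}.
We proceed in three steps.

\textbf{Step 1.} We find an irreducible $Q\in\bZ[T]_{\le n}$ for which
$t=h(Q)$ satisfies
\begin{equation}
\label{step1}
 4ct\le X\le(1-\delta)t \et v(Q)\ge Wt-O(1).
\end{equation}
Put $Y=X/(4c)$ and let $P$ satisfy \eqref{F2} with $Y$ in place of $t$. If all
irreducible factors of $P$ had degree less than $W-n$, Lemma \ref{known} (ii)
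would give $v(P)\le W'h(P)+O(1)$ for a fixed $W'<W$, in contradiction with
\eqref{F2}. So $P=QR$, where $Q$ is irreducible of degree at least $W-n$ and
$\deg R<cn$. The same lemma gives $v(R)\le(1+c)n\,h(R)+O(1)$. With $t=h(Q)$, we
have $h(R)<Y-t$, and thus
\[
 v(Q)\ge WY-(1+c)n(Y-t)-O(1)\ge Wt+(1-2c)n(Y-t)-O(1).
\]
We compare this to \eqref{F1} with $\Theta=n/(4c)+n/8$, and obtain
\[
 (1-2c)Y\le\Big(\frac1{4c}-\frac78-c\Big)t+O(1).
\]
The coefficient of $t$ is smaller than $(1-2c)(1-\delta)/(4c)$. Since $t<Y$,
this proves \eqref{step1}.

\textbf{Step 2.} Let $P_1$ and $P_2$ satisfy \eqref{F2} with the parameters
$t_1=(1-\delta)t$ and $t$ respectively. Both are prime to $Q$. Put $d=\deg Q$,
and let $\mu$ be the least integer for which there is a relation
\begin{equation}
\label{syz}
 B_1P_1+B_2P_2+B_3Q=0
\end{equation}
with $B_1,B_2\in\bQ[T]_{\le\mu}$ not both zero and $B_3\in\bQ[T]$. Counting
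dimensions in the field $\bQ[T]/(Q)$, we see that $2\mu\le d$. So $B_1$ and
$B_2$ are both non-zero, and they are coprime by minimality of $\mu$. We scale
the relation so that the coefficients of $B_1,B_2,B_3$ form a set of relatively
prime integers. Put $\ell=d-\mu$ and consider the map
\[
 \bZ[T]_{<\ell}\times\bZ[T]_{<\ell}\times\bZ[T]_{<n-\mu}
 \longrightarrow\bZ[T]_{<n+\ell}
\]
which sends $(U_1,U_2,U_3)$ to $U_1P_1+U_2P_2+U_3Q$.
For a triple in its kernel, $U_1B_2-U_2B_1$ is divisible by $Q$ and has degree
less than $d$, so it is zero. By Gauss's lemma, the kernel thus consists of the
triples $U(B_1,B_2,B_3)$ with $U\in\bZ[T]_{<\ell-\mu}$, and the image has full
rank $n+\ell$. Define
\[
 q=\min\{Wt,\ t_1-\log|P_1(\xi)|\}\ge Wt_1.
\]
Then $\|P_1\|_q\ll e^{t_1}$, while $\|P_2\|_q$ and $\|Q\|_q$ are $\ll e^t$. We
apply Lemma \ref{covol} with the weights $t_1,t,t$, and we write
$\sigma=t+a$. Here $a\ge0$ because $B_2\neq0$. As the image has covolume
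$\gg e^q$, we find
\[
 q\le \ell t_1+\ell t+(n-\mu)t-(\ell-\mu)(t+a)+O(1).
\]
Put $\nu=n-\ell$, so that $\nu\ge\mu$ and $d-2\mu\ge n-2\nu$. The above
inequality becomes
\begin{equation}
\label{main1}
 q\le(2-\delta)nt-\nu(1-\delta)t-(d-2\mu)a+O(1).
\end{equation}

\textbf{Step 3.} Since $q\ge(2-c)(1-\delta)nt$, it follows from \eqref{main1}
that
\[
 \nu(1-\delta)t+(d-2\mu)a\le\rho nt+O(1),
 \quad\text{where } \rho=\delta+c(1-\delta).
\]
We have $\rho/(1-\delta)\le 1/9+1/5<1/3$. So $\mu\le\nu\le k$ and
$d-2\mu\ge n-2\nu\ge n/3$. Using $1-\delta\ge2\rho$, we also get
$a\le\rho t+O(1)$. Since $\rho+\delta<4c$, the number
$b=\sigma-t_1=a+\delta t$ satisfies $h(B_1)\le b<X$.

We claim that $|B_1(\xi)|\ll e^{b+q-Wt}$. This is clear if $q=Wt$. Otherwise
$|P_1(\xi)|=e^{t_1-q}$, and the claim follows from \eqref{syz} because its
last two terms are $\ll e^{\sigma-Wt}$ at $\xi$. Lemma \ref{gelfond} now gives
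\[
 Wt-q\le\mu X+kb+O(1)\le\nu(1-\delta)t+\frac n3(a+\delta t)+O(1).
\]
Adding this to \eqref{main1}, we obtain
$Wt\le(2-2\delta/3)nt+O(1)=(2-c)nt+O(1)$. This is a contradiction when $X$ is
large. \qed

\subsection*{Proof of (ii)}
Put
\[
 N=n+2,\quad c=\frac{n}{50\theta_n}<\frac1{50},\quad
 \Omega=\Big(\frac12+c\Big)N,\quad \delta=6c,\quad
 k=\Big\lfloor\frac N8\Big\rfloor .
\]
By Theorem A, it suffices to show that $\omega_n\ge\Omega$. Suppose that this
is false. Let $X$ be a large number provided by Lemma \ref{gelfond}, and put
$t=X/(16c)$. Let $y_1$ and $y_2$ satisfy \eqref{F3} with the parameters $t_1=t$
and $t_2=(1-\delta)t$ respectively, and put $q=\max\{q(y_1),q(y_2)\}\le\Omega t$.

\textbf{Step 1.} For $0\le j\le n$, let $K_j$ be the space of pairs
$(U_1,U_2)$ of elements of $\bQ[T]_{\le j}$ such that $U_1y_1+U_2y_2$ vanishes
on $\bR[T]_{\le n-j}$. Its dimension is at least $3j+1-n$. So the least $\mu$
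with $K_\mu\neq0$ satisfies $\mu\le N/3<N-\Omega$. Choose $(B_1,B_2)\in K_\mu$
whose coefficients form a set of relatively prime integers. By Lemma
\ref{nondeg}, both $B_1$ and $B_2$ are non-zero.

For $j\ge\mu$, the space $K_j$ contains the pairs $U(B_1,B_2)$ with
$\deg U\le j-\mu$. Let $\ell\ge\mu$ be the least integer for which $K_\ell$
contains further pairs. It exists by the above bound on the dimension, and
$\ell\ge1$ since $y_1\neq0$. Let $\Lambda$ be the group generated by the
restrictions of the forms $T^iy_1$ and $T^iy_2$ with $0\le i<\ell$ to
$\bR[T]_{\le n+1-\ell}$. The relations among these generators form the space
$K_{\ell-1}$. So $\Lambda$ has rank $d=\ell+\mu$, and its common kernel $V$ in
$\bQ[T]_{\le n+1-\ell}$ has dimension
\[
 r=N-\ell-d=N-2d+\mu\ge0.
\]

We claim that $V=P\,\bQ[T]_{<r}$ for some primitive $P\in\bZ[T]$. This is clear
if $r\le1$. If $r\ge2$, consider the common kernel $V'$ in $\bQ[T]_{\le n-\ell}$
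of the forms $T^iy_1$ and $T^iy_2$ with $0\le i\le\ell$. By the choice of
$\ell$, these forms span a space of dimension at most $d$, and so
$\dim V'\ge r-1$. Since $V'+TV'\subseteq V$, the claim follows from Lemma
\ref{growth} applied to $V'$.

If $r\ge1$, then $\deg P\le d\le n$, and both $Py_1$ and $Py_2$ vanish on
$\bR[T]_{\le n-d}$. Lemma \ref{nondeg} and \eqref{kill} then give
$d\ge N-\Omega$ and $v(P)\ge q-O(1)$. If $r=0$, we have $d\ge N/2$. Thus, in
both cases,
\begin{equation}
\label{dlarge}
 d\ge(1/2-c)N.
\end{equation}

\textbf{Step 2.} We bound the covolume of $\Lambda$ from below by Lemma
\ref{dualcovol}, and from above by Lemma \ref{covol} with the weights
$-t_1,-t_2$. Write $\sigma=\max_i(h(B_i)-t_i)=a-t_2$, where $a\ge0$. This gives
$q\ge r\,h(P)+\ell(t_1+t_2)+(\ell-\mu)\sigma-O(1)$, that is
\begin{equation}
\label{pre2}
 q\ge r\,h(P)+dt-\mu\delta t+(d-2\mu)a-O(1).
\end{equation}
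As $2\mu\le d$, we deduce from \eqref{dlarge} and \eqref{pre2} that
$q\ge(1/2-c)(1-3c)Nt-O(1)\ge0.45Nt$. If $r\ge1$, the inequality \eqref{F1} with
$\Theta=45\theta_n/44$ then yields $h(P)\ge22ct-O(1)$. Moreover, since $44c<1$,
we have
\[
 22c(N-2d)+d\ge(1/2-c)N
\]
by \eqref{dlarge}. Substituting these estimates into \eqref{pre2}, and recalling
that $(22c-\delta)t=X$, we obtain
\begin{equation}
\label{main2}
 q\ge(1/2-c)Nt+\mu X+(d-2\mu)a-O(1).
\end{equation}

\textbf{Step 3.} Since $q\le\Omega t$, it follows from \eqref{main2} that
\[
 16c\mu t+(d-2\mu)a\le2cNt+O(1).
\]
So $\mu\le k$, then $d-2\mu\ge0.23N\ge k$, and finally $a\le9ct$. Thus the number
$b=\sigma+t=a+\delta t$ satisfies $h(B_1)\le b\le15ct<X$.

By \eqref{F3}, the relation $y_1(B_1)+y_2(B_2)=0$ gives
\[
 |y_1(1)B_1(\xi)|\le|y_2(1)B_2(\xi)|+O(e^\sigma)\ll e^{\sigma+q(y_2)},
\]
and so $|B_1(\xi)|\ll e^{b+q(y_2)-q(y_1)}$. By Lemma \ref{gelfond}, the difference
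$q(y_1)-q(y_2)$ is therefore at most $\mu X+kb+O(1)$. As
$q(y_2)\le\Omega t_2$, we conclude that
\[
 q\le(1/2+c)(1-\delta)Nt+\mu X+k(a+\delta t)+O(1).
\]
Comparing with \eqref{main2} and letting $X\to\infty$, we find
$\delta(1/2+c-1/8)\le2c$. This is false because $\delta=6c$. \qed

\subsection*{Proof of Corollary \ref{cor2}}
For an $S$-number, (i) follows directly from Theorem C. If $w_k$ is infinite
for some $k$, then Lemma \ref{known} gives $\omega_n\ge n+2-k$ and
$\hth_n\le n+k$ for all $n\ge k$, and (i) holds again.

To prove (ii), put $w=17n/9-1$ and suppose that $\hw_n^*>w$. We first bound
$w_n$, as in \cite{BuS}. For each large $t$, there is an irreducible
$P\in\bZ[T]_{\le n}$ with $h(P)\le t$ and $|P(\xi)|\le e^{-wt}$. Since
$w_n\ge\hw_n^*>w$, we can compute $w_n$ using only irreducible
$Q\in\bZ[T]_{\le n}$ of large height for which $s=-\log|Q(\xi)|$ is at least
$w\,h(Q)$. For such $Q$, take $t=(s+1)/w>h(Q)$. Then $|P(\xi)|<|Q(\xi)|$, so $P$
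and $Q$ are coprime, and \eqref{res} gives
\[
 s\le n\,h(P)+n\,h(Q)-\min\{h(P),h(Q)\}+O(1)\le nt+(n-1)h(Q)+O(1).
\]
Consequently, as $n\ge3$,
\[
 w_n\le\frac{(n-1)w}{w-n}=\frac{(n-1)(17n-9)}{8n-9}\le\frac{9n}{4}-1.
\]
Theorem C (i) now yields $\hw_n^*\le\hw_n\le17n/9-1$, a contradiction. \qed

\begin{thebibliography}{99}

\bibitem{BaS}
D.~Badziahin and J.~Schleischitz, An improved bound in Wirsing's problem,
\emph{Trans.\ Amer.\ Math.\ Soc.} \textbf{374} (2021), 1847--1861.

\bibitem{BL}
Y.~Bugeaud and M.~Laurent, Exponents of Diophantine approximation and Sturmian
continued fractions, \emph{Ann.\ Inst.\ Fourier} \textbf{55} (2005), 773--804.

\bibitem{BuS}
Y.~Bugeaud and J.~Schleischitz, On uniform approximation to real numbers,
\emph{Acta Arith.} \textbf{175} (2016), 255--268.

\bibitem{DS}
H.~Davenport and W.~M.~Schmidt, Approximation to real numbers by algebraic
integers, \emph{Acta Arith.} \textbf{15} (1969), 393--416.

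\bibitem{La}
M.~Laurent, Simultaneous rational approximation to the successive powers of a
real number, \emph{Indag.\ Math.} \textbf{14} (2003), 45--53.

\bibitem{Po24}
A.~Po\"els, On uniform polynomial approximation,
\emph{J.\ \'Ec.\ polytech.\ Math.} \textbf{11} (2024), 769--807.

\bibitem{Po25}
A.~Po\"els, On approximation to a real number by algebraic numbers of bounded
degree, \emph{Ann.\ of Math.} \textbf{201} (2025), 307--330.

\bibitem{PR}
A.~Po\"els and D.~Roy, Simultaneous rational approximation to successive powers
of a real number, \emph{Trans.\ Amer.\ Math.\ Soc.} \textbf{375} (2022),
6385--6415.

\bibitem{R03}
D.~Roy, Approximation to real numbers by cubic algebraic integers (II),
\emph{Ann.\ of Math.} \textbf{158} (2003), 1081--1087.

\bibitem{R14}
D.~Roy, Diophantine approximation with sign constraints,
\emph{Monatsh.\ Math.} \textbf{173} (2014), 417--432.

\bibitem{Sch}
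J.~Schleischitz, On uniform approximation to successive powers of a real number,
\emph{Indag.\ Math.} \textbf{28} (2017), 406--423.

\bibitem{Sc76}
W.~M.~Schmidt, Two questions in Diophantine approximation,
\emph{Monatsh.\ Math.} \textbf{82} (1976), 237--245.

\bibitem{Wi}
E.~Wirsing, Approximation mit algebraischen Zahlen beschr\"ankten Grades,
\emph{J.\ Reine Angew.\ Math.} \textbf{206} (1961), 67--77.

\end{thebibliography}

\end{document}
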